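\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remarks}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Td}{\mathbb T^d}
\newcommand{\fs}{\mathfrak S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Qe}{Q^{\mathrm{eff}}}
\newcommand{\imj}{{i\setminus j}}
\newcommand{\jmi}{{j\setminus i}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}

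\begin{document}
\title[Propagation of chaos down to the Smoluchowski scale]{Optimal Entropy Estimates for the Bimolecular Reaction-Diffusion Model down to the Smoluchowski Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the system of $N$ reacting Brownian particles on $\Td$ studied by Lim, Lu and Nolen, with reaction kernels of range $r$. Their relative entropy estimate carries a constant of size $\exp(Cr^{-d})$, so that $r$ can shrink only logarithmically in $N$. We prove an estimate with the optimal dependence on $N$ and $r$. It holds for every bimolecular network, for arbitrary diffusivities, in every dimension, and for every radius down to the Smoluchowski scale, below which the reactions disappear from the limit. In dimension three this is the range $r\gtrsim1/N$, and throughout it the normalized entropy relative to an explicit product law is $O(1/N)$. At the Smoluchowski scale the limit is a local reaction-diffusion system whose rates come from a matrix-valued cell problem. The proof uses a reference law corrected by pair correlations, and an a priori bound which prevents the particles from clustering.
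\end{abstract}
\maketitle

\section{Introduction}

This paper concerns a particle model for chemical reactions in solution. There are $N$ particles on the torus $\Td$, each belonging to one of the species $S_1,\dots,S_n$ and diffusing at a speed determined by its species. Two particles at relative position $z$ can undergo a reaction
\[
S_k+S_l\xrightarrow{R}S_{k'}+S_{l'}
\]
at rate $N^{-1}r^{-d}\Phi_R(z/r)$, where $r$ is the reaction radius. For fixed $r$, Lim, Lu and Nolen \cite{LLN} proved that the normalized relative entropy between the law of this system and the tensorized solution of a nonlocal mean field equation remains of order $1/N$. Their constant grows like $\exp(Cr^{-d})$. They pointed out that this leads to the usual local reaction-diffusion equations when $r\gg(\log N)^{-1/d}$, subject to uniform bounds and a convergence statement for the mean field equation, which they left open.

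A molecule is far smaller than this. To see what happens for small radii, take $d=3$ and the single reaction $S_1+S_2\to2S_2$, with diffusivities $a_1,a_2$. A particle meets about $Nr$ others in unit time, so reactions remain visible as long as $\gamma=1/(Nr)$ is bounded. For $r\to0$ the limit is
\[
\partial_tu_1=a_1\Delta u_1-\lambda u_1u_2,\qquad \partial_tu_2=a_2\Delta u_2+\lambda u_1u_2 .
\]
When $\gamma$ is of order one, the supply of reactive pairs is depleted at distances of order $r$. The rate is then not $\int\Phi$ but
\[
\lambda=\int_{\R^3}\Phi\,\mathsf p,\qquad\text{where }(a_1+a_2)\Delta\mathsf p=\gamma\Phi\,\mathsf p,\quad \mathsf p(\infty)=1 .
\]
In this example, our main result (Theorem \ref{main}) shows that the entropy bound $O(1/N)$ still holds at $r=1/N$. More generally it treats all networks, all dimensions and all radii down to the critical one. Theorem \ref{sharp} shows that none of its error terms can be improved.

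We next describe earlier work. For kernels of fixed range, Isaacson, Ma and Spiliopoulos \cite{IMS1} obtained the mean field limit for more general networks. In \cite{IMS2} they showed that the limit equation is within $O(r^2)$ of the local one, the limit $N\to\infty$ being taken first. Lim and Zhang \cite{LZ} extended the entropy method of \cite{LLN} to bounded jump kernels depending nonlinearly on the empirical measure. Moderately interacting reaction models go back to Oelschl\"ager \cite{Oel} and Nappo, Orlandi and Rost \cite{NOR}. Quantitative entropy bounds for a one-species lattice model were found by Jara and Menezes \cite{JM}.

At the critical scale, Lang and Nguyen \cite{LN} and Sznitman \cite{Szn} treated coagulating and annihilating spheres with a common diffusivity. The closest results are those of Hammond and Rezakhanlou \cite{HR1,HR2}. They derived Smoluchowski's coagulation equation with mass-dependent diffusivities, under a hypothesis linking diffusivities and reaction rates, and the scalar cell problem above appears in their work. Their theorems give weak convergence of the empirical measure, without a rate. In those models every reaction removes particles. Here a pair may react repeatedly during one encounter, and a reaction may raise or lower the diffusivities. To our knowledge, even the qualitative limit at the critical scale is new for general networks.

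Our proof follows the relative entropy method of Yau \cite{Yau} and of Jabin and Wang \cite{JW}. At the critical scale, the Fisher information relative to a product law is expected to be of order $N$, so a product is too crude a reference. We therefore multiply it by a pair factor built from the cell problem. Such factors go back to Jastrow \cite{Jas}, and they play a similar role for dilute Bose gases \cite{ESY}; compare also the modulated free energy of \cite{BJW}. The factor removes the singular two-body terms and creates three-body terms, which we absorb into the entropy dissipation.

For this we need to know beforehand that a ball of radius $s$ contains $O(1+Ns^{d-2+\delta})$ particles, for some $\delta>0$. We prove this with a supersolution that works however the diffusivities switch. The gain $\delta$ is an instance of the anomalous exponent of the Barenblatt equation \cite{KPV}. A gain of the same kind underlies the regularity theory for quadratic reaction-diffusion systems \cite{CGV,FMT}.

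Section \ref{setting} contains the setting and the results, and Section \ref{apriori} the a priori bounds. The main theorem is proved in Section \ref{proof}, using two inequalities which are established in Section \ref{ineq}. Section \ref{lower} proves optimality. An appendix (Section \ref{appen}) treats the cell problem and the limit equations.

\section{Setting and Main Results}\label{setting}

\subsection{The particle system}
Let $\fs=\{1,\dots,n\}$ and $\Pi=\Td\times\fs$, where $\Td=\R^d/\mathbb Z^d$. We write $y=(x,\xi)\in\Pi$, and $dy$ for the product of Lebesgue and counting measure. For $z\in\Td$, $|z|$ is the distance to $0$. Species $\xi$ has diffusivity $a_\xi=\sigma(\xi)^2/2\in[a_-,a_+]$, with $a_->0$.

The network is a finite set of reactions $R:(k,l)\to(k',l')$. Each has an even, nonnegative profile $\Phi_R\in L^\infty(\R^d)$ which vanishes outside the unit ball. For $0<r\le1/4$, set $\Phi_R^r=r^{-d}\Phi_R(\cdot/r)$, viewed as a function on $\Td$. As in \cite{LLN}, the positions satisfy $dX^i_t=\sigma(\Xi^i_t)\,dB^i_t$ with independent Brownian motions $B^i$. An ordered pair $(i,j)$ with types $(k,l)$ acquires the types $(k',l')$ at rate $N^{-1}\Phi^r_R(X^i_t-X^j_t)$.

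A \emph{rate matrix} is a matrix indexed by $\fs^2$ with nonnegative off-diagonal entries and zero column sums, which commutes with the swap $(\xi,\xi')\mapsto(\xi',\xi)$. Let $Q(z)$ be the rate matrix for which two particles at relative position $z$ pass from types $\beta\in\fs^2$ to types $\alpha\ne\beta$ at rate $Q_{\alpha\beta}(z)/N$. Thus $R$ contributes $\Phi^r_R$ to the transitions $(k,l)\to(k',l')$ and $(l,k)\to(l',k')$. The density $\rho_N$ of the system satisfies
\begin{equation}\label{FP}
\partial_t\rho_N=\sum_ia_{\xi_i}\Delta_{x_i}\rho_N+\cS^*\rho_N,\qquad \cS^*=\frac1N\sum_{i<j}Q(x_i-x_j),
\end{equation}
where $Q(x_i-x_j)$ acts on the variables $(\xi_i,\xi_j)$. We denote the $k$-particle marginal by $\rho_{k,N}$, and put $\cH_N(\rho\|\pi)=N^{-1}\int\rho\log(\rho/\pi)$.

Two parameters govern the dependence on $r$. Define
\begin{equation}\label{param}
g(s)=\begin{cases}1,&d=1,\\ \log(e/s),&d=2,\\ s^{2-d},&d\ge3,\end{cases}
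\qquad \gamma=\frac{g(r)}N,\qquad
\kappa=\begin{cases}1,&d\le3,\\ \log(1/r),&d=4,\\ r^{4-d},&d\ge5.\end{cases}
\end{equation}
The Smoluchowski scale is $\gamma\asymp1$. We always assume $\gamma\le\gamma_0$, where $\gamma_0$ is fixed but arbitrarily large. This implies that $\kappa/N\to0$ as $N\to\infty$.

\subsection{The limit equations}
We regard a function $u$ on $\Pi$ also as an $\R^n$-valued function of $x$. Given a matrix-valued measure $\mathsf A$ on $\Td$, consider
\begin{equation}\label{PDE}
\partial_tu=a_\xi\Delta u+\cT_{\mathsf A}(u),\qquad
\cT_{\mathsf A}(u)(x,\xi)=\sum_{\xi'}\int\big[\mathsf A(dz)\,u(x)\otimes u(x-z)\big]_{(\xi,\xi')}.
\end{equation}
The choice $\mathsf A=Q(z)\,dz$ gives the nonlocal mean field equation of \cite{LLN}. The choice $\mathsf A=\bar Q\delta_0$, with $\bar Q=\int Q$, gives the classical mass action system. Whenever $\mathsf A$ takes values in rate matrices, \eqref{PDE} has a global solution (Proposition \ref{wellposed}).

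Let $\Omega=\R^d$ if $d\ge3$, and let $\Omega$ be the unit ball if $d\le2$. Let $\mathsf G$ be the Green function of $-\Delta$ on $\Omega$, and let $D=\operatorname{diag}(a_\xi+a_{\xi'})$. The \emph{cell problem} is $D\Delta P+N^{-1}QP=0$ in $\Omega$, with $P=\Id$ on the boundary or at infinity. Its integral form and the \emph{effective rate matrix} are
\begin{equation}\label{cell}
P(z)=\Id+\frac1ND^{-1}\int\mathsf G(z,z')Q(z')P(z')\,dz',\qquad \Qe=\int QP .
\end{equation}
By Proposition \ref{cellprop}, there is a unique bounded solution, $\Qe$ is a rate matrix, and $\Qe=\bar Q+O(\gamma)$.

\subsection{Main results}

\begin{theorem}\label{main}
Let $d\ge1$ and $T,\gamma_0,C_0>0$, and let $\bar\rho_0$ be a strictly positive $C^2$ probability density on $\Pi$. Let $N\ge2$ and $0<r\le1/4$ satisfy $\gamma\le\gamma_0$. Assume that $\rho_N(0)$ is symmetric and that
\begin{equation}\label{init}
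\|\rho_{k,N}(0)\|_{L^\infty}\le C_0^k,\qquad 1\le k\le N .
\end{equation}
There is a constant $C$, independent of $N$, $r$ and $\rho_N(0)$, such that the following hold for $t\in[0,T]$.

\textup{(i)} If $\bar\rho$ solves the nonlocal equation \eqref{PDE} with $\mathsf A=Q\,dz$ and initial value $\bar\rho_0$, then
\[
\cH_N(\rho_N\|\bar\rho^{\otimes N})(t)\le C\Big(\cH_N(\rho_N\|\bar\rho^{\otimes N})(0)+\frac\kappa N+\gamma^2\Big).
\]

\textup{(ii)} If $\bar\rho$ solves the local equation \eqref{PDE} with $\mathsf A=\Qe\delta_0$ and initial value $\bar\rho_0$, then
\[
\cH_N(\rho_N\|\bar\rho^{\otimes N})(t)\le C\Big(\cH_N(\rho_N\|\bar\rho^{\otimes N})(0)+\frac\kappa N+r^4\Big).
\]
\end{theorem}

Both estimates are attained throughout the range of parameters.

\begin{theorem}\label{sharp}
Consider the single reaction $S_1+S_1\to S_2+S_3$, with $\int\Phi>0$ and $a_2=a_3$. Let $\bar\rho_0$ be as above, with $\bar\rho_0(\cdot,2)=\bar\rho_0(\cdot,3)$ and $\bar\rho_0(\cdot,1)$ nonconstant, and let $\rho_N(0)=\bar\rho_0^{\otimes N}$. There is $c>0$ such that, for all large $N$ and all $r\le1/4$ with $\gamma\le\gamma_0$,
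\[
\sup_{t\le T}\cH_N(\rho_N\|\bar\rho^{\otimes N})(t)\ge
\begin{cases}c\,(\kappa/N+\gamma^2)&\text{in case \textup{(i)}},\\ c\,(\kappa/N+r^4)&\text{in case \textup{(ii)}}.\end{cases}
\]
\end{theorem}

\begin{corollary}[Propagation of chaos]
In the setting of Theorem \ref{main}, let $N\to\infty$ with $r\to0$, $\gamma\to\gamma_\infty<\infty$ and $\cH_N(\rho_N(0)\|\bar\rho_0^{\otimes N})\to0$. Then $\Qe$ converges to a rate matrix $Q^\infty$, which equals $\bar Q$ if $\gamma_\infty=0$. If $u$ solves \eqref{PDE} with $\mathsf A=Q^\infty\delta_0$ and initial value $\bar\rho_0$, then $\rho_{k,N}(t)\to u(t)^{\otimes k}$ in $L^1$ for each $k$, uniformly on $[0,T]$.
\end{corollary}

\begin{proof}
The convergence of $\Qe$ follows from Proposition \ref{cellprop}. By Proposition \ref{wellposed} and Gr\"onwall's lemma, the solution $\bar\rho$ in (ii) converges uniformly to $u$. Superadditivity of relative entropy and Pinsker's inequality give
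\begin{equation}\label{pinsker}
\|\rho_{k,N}-\bar\rho^{\otimes k}\|_{L^1}^2\le2k\,\cH_N(\rho_N\|\bar\rho^{\otimes N}),
\end{equation}
and the right side tends to zero.
\end{proof}

\begin{rem}
1. We have $\min(\gamma^2,r^4)\le\gamma r^2\le C\kappa/N$. Hence, for $\rho_N(0)=\bar\rho_0^{\otimes N}$, one of the two bounds is always $O(\kappa/N)$, which is $O(1/N)$ for $d\le3$. For $d=3$, (i) gives this rate when $r\ge N^{-1/2}$, and (ii) gives it when $N^{-1}\lesssim r\le N^{-1/4}$.

2. The range $\gamma\le\gamma_0$ covers every scaling in which reactions survive. Indeed, $X^1-X^j$ is a time-changed Brownian motion with bounded speed and bounded initial density. It therefore comes within $r$ of the origin before time $T$ with probability $O(1/g(r))$. So the probability that particle $1$ reacts at all is $O(1/\gamma)$.

3. Besides compact support of the profiles, we assume two things which \cite{LLN} does not need for fixed $r$: that $\bar\rho_0\in C^2$, and \eqref{init}. The latter holds for independent particles with any bounded density. It excludes initial clusters, and we do not know whether it can be dropped. Optimality refers to the entropy of the full law. We do not study the finer rates for marginals, in the sense of \cite{Lac}.
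\end{rem}

\section{A Priori Bounds for the Process}\label{apriori}

\subsection{Constants and kernels}
The constants $c,C>0$ depend only on the fixed data of Theorem \ref{main} and, in Sections \ref{proof} and \ref{ineq}, on the bounds for the function $u$ considered there. Constants $C_*$ may depend in addition on three auxiliary parameters $\ell,L,\tau$, which will be fixed independently of $N$ and $r$. ``Large $N$'' means $N\ge C_*$. A subscript $ij$ denotes evaluation at $x_i-x_j$ or at $(y_i,y_j)$, and $p_t$ is the kernel of $e^{t\Delta}$.

We use three nonincreasing functions of $|z|$:
\[
G=g(r+|z|),\qquad \Gamma=(r+|z|)^{1-d},\qquad K=r^{-d}\one_{\{|z|\le r\}}+N^{-1}\Gamma^2+(r+|z|)^{-d+\delta/2},
\]
where $\delta=\frac12(a_-/2a_+)^{d/2}$. We also put $d_*=d-2+\delta$. Since $\int\Gamma^2\le Cg(r)\le CN$, we have
\begin{equation}\label{kernels}
\begin{gathered}
c\le G\le\gamma_0N,\qquad G\le C\Gamma\le CK,\qquad |Q|\le CK,\\
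K\le C(r+|z|)^{-d},\qquad\|K\|_1\le C,\qquad \|G\|_2^2\le C\kappa .
\end{gathered}
\end{equation}
If $s\le1$, $0\le K'\le C(s+|z|)^{-d}$ and $\|K'\|_1\le C$, then
\begin{equation}\label{conv}
K'*g(|\cdot|)\le Cg(s),\qquad (K'*|\cdot|^{1-d})(z)\le C(s+|z|)^{1-d}.
\end{equation}
To see this, use the pointwise bound on $K'$ within distance $s$, respectively $(s+|z|)/2$, of the singularity, and the $L^1$ bound elsewhere.

\subsection{A supersolution for all diffusivities}

\begin{lemma}\label{barrier}
For $0<s\le2\sqrt d$ there is a smooth $\varphi\ge0$ on $[0,T]\times\Td$ such that $\partial_t\varphi\ge a\Delta\varphi$ for all $a\in[a_-,a_+]$, and
\[
\varphi(t,x)\ge1\quad\text{if }t\le s^2,\ |x|\le2s,\qquad\qquad \int\varphi(t,x)\,dx\le Cs^{d_*+\delta}.
\]
\end{lemma}

\begin{proof}
Let $\psi_t=\int_{a_-t}^{2a_+t}p_{t'}\,dt'$. Then
\[
(\partial_t-a\Delta)\psi_t=(2a_+-a)p_{2a_+t}+(a-a_-)p_{a_-t}\ge a_+p_{2a_+t}.
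\]
On the interval of integration, $p_{t'}\le(2a_+/a_-)^{d/2}p_{2a_+t}$. The right side is therefore at least $\delta\psi_t/t$, and $t^{-\delta}\psi_t$ is a supersolution. The function $\varphi(t)=Cs^{d-2+2\delta}(t+s^2)^{-\delta}\psi_{t+s^2}$ has the required properties.
\end{proof}

\subsection{Dilute configurations}
For $d\ge2$, call a family of at most $N$ points of $\Td$ \emph{$M$-dilute} if every ball of radius $s>0$ contains at most $M(1+Ns^{d_*})$ of them. For $d=1$, every family is called $M$-dilute. Let $\cD\subset\Pi^N$ be the set of configurations with $M$-dilute positions.

\begin{lemma}\label{dilute}
There is $M\le C$ such that, for large $N$, the process stays in $\cD$ during $[0,T]$ with probability at least $1-N^{-20}$. Moreover,
\begin{equation}\label{negl}
\mathfrak n(t):=N^3\int_{\cD^c}\sum_{i\ne j}K_{ij}\,\rho_N(t)\qquad\text{satisfies}\qquad\int_0^T\mathfrak n\le1 .
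\end{equation}
\end{lemma}

\begin{proof}
Let $d\ge2$. Fix $s$, $x$, a time $t_1\le T$ and $k$ of the particles. By It\^o's formula and Lemma \ref{barrier}, the product of $\varphi(t_1-t,X^i_t-x)$ over these particles is a nonnegative supermartingale on $[0,t_1]$. By \eqref{init}, its initial mean is at most $(Cs^{d_*+\delta})^k$. This bounds the probability that the $k$ particles are simultaneously in $B(x,2s)$ at some time in $[t_1-s^2,t_1]$.

Take $k=\lceil M'(1+Ns^{d_*})\rceil$ and sum over the at most $(eN/k)^k$ choices of particles. The result is at most $(Cs^\delta/M')^k$. For large $M'$, this is at most $N^{-\delta M'/(2d_*)}$ if $s\le N^{-1/(2d_*)}$, and at most $2^{-\sqrt N}$ otherwise. Now take a union over $s=2^mN^{-1/d_*}\le2\sqrt d$ with $m\ge0$, over $x$ in an $s$-net, and over $t_1$ in a grid of mesh $s^2$. The number of events is bounded by a power of $N$ independent of $M'$. Smaller balls are covered by the case $m=0$. The first claim follows, with $M=CM'$.

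For the second claim, let $-\Delta\phi=K-\int K$ with $\int\phi=0$. By \eqref{conv}, $|\phi|\le Cg(r)\le CN$. It\^o's formula for $\phi(X^i-X^j)$ shows that the conditional expectation of $\int_t^TK(X^i-X^j)$, given the past at time $t$, is at most $CN$. Hence $\int_0^TK(X^i-X^j)$ has second moment at most $CN^2$. By the Cauchy--Schwarz inequality, $\int_0^T\mathfrak n\le CN^3\cdot N^2\cdot N\cdot N^{-10}$.
\end{proof}

We fix this $M$. For a kernel $K'$, put $[K']=N^{-1}\int K'(z)g(|z|)\,dz$.

\begin{lemma}\label{potential}
Let $\nu=N^{-1}\sum\delta_{x_i}$, where the points form an $(M+1)$-dilute family. Then
\begin{equation}\label{pot1}
G*\nu\le C,\qquad(\Gamma^2/K)*\nu\le C .
\end{equation}
If $K'\ge0$ is a bounded nonincreasing function of $|z|$ with $\|K'\|_1\le C$, and $\tau\le1$, then
\begin{equation}\label{pot2}
\int_0^\tau p_t*K'*\nu\,dt\le C\big([K']+\tau^{\delta/2}\big).
\end{equation}
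If $d\ge2$, $L\ge1$ and $\ell\le1$, then
\begin{equation}\label{pot3}
\big(\min(G,N/L)\one_{\{|z|\le2\ell\}}\big)*\nu\le C\big(L^{-1}+\ell^{\delta/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
If $d=1$, the kernels in \eqref{pot1} are bounded, and $\|p_t\|_\infty\le Ct^{-1/2}$ gives \eqref{pot2}. Let $d\ge2$. Lift $\nu$ periodically to $\R^d$, and regard the kernels as radial functions supported in $|z|\le\sqrt d/2$. Then $\nu(B(x,s))\le C(N^{-1}+s^{d_*}+s^d)$. Integrating over level sets, we obtain for every radial nonincreasing $\phi\ge0$
\[
\phi*\nu\le\frac CN\phi(0)+C\int_{\R^d}\phi(z)\big(1+|z|^{\delta-2}\big)dz .
\]
This gives \eqref{pot1}, since $\Gamma^2/K\le\min(N,|z|^{2-d-\delta/2})$, and it gives \eqref{pot3}. For \eqref{pot2}, take $\phi=\int_0^\tau p_t*K'\,dt$ on $\R^d$. This function is radial and nonincreasing, and $\phi(0)\le CN[K']$. Finally, $p_t*|\cdot|^{\delta-2}\le Ct^{\delta/2-1}$.
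\end{proof}

\section{Proof of the Entropy Estimate (Theorem \ref{main})}\label{proof}

Both parts of the theorem come from one stability estimate.

\begin{proposition}\label{stab}
Let $\rho_N$ be as in Theorem \ref{main}. Let $u(t)$, $0\le t\le T$, be probability densities on $\Pi$ such that $u$, $1/u$, $\partial_tu$, $\nabla u$ and $\nabla^2u$ are continuous and bounded by $C$. Put
\[
\cT=\partial_tu-a_\xi\Delta u,\qquad\mathfrak e=\|\cT-\cT_{QP}(u)\|_{L^\infty},\qquad H=N\,\cH_N(\rho_N\|u^{\otimes N}).
\]
Then $H(t)\le C(H(0)+\kappa+N\mathfrak e^2)$ for $t\le T$.
\end{proposition}

Proposition \ref{wellposed} provides the required bounds for $u=\bar\rho$. In case (i), $\mathfrak e\le C\gamma$, because $|P-\Id|\le C\gamma$ on the support of $Q$. In case (ii), Taylor's formula gives $\mathfrak e\le Cr^2$, because $QP$ is even and has integral $\Qe$. Theorem \ref{main} follows.

In proving the proposition we may take $N$ large. Indeed, if $N$ is bounded, then either $d=1$ or $r\ge c$. In both cases $\|p_t*|Q|\|_\infty\le Ct^{-1/2}$ for bounded $t$, so Duhamel's formula and \eqref{init} give $\rho_N\le C$ and $H\le C$.

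We may also take $\rho_N(0)$ smooth and positive. To see this, assume $C_0\ge1$, mollify $\rho_N(0)$ and mix it with the uniform density. This preserves \eqref{init}, the initial entropy converges, and $H(t)$ is lower semicontinuous. Now $\rho=\rho_N$ is bounded above and below, and $\partial_t\rho$ and $\nabla^2\rho$ belong to every $L^p$ with $p<\infty$. This justifies the computations below. We write $\E$ for integration against $\rho(t)$, and $u_i=u(t,y_i)$.

\subsection{The corrected reference law}
Fix a smooth radial $\chi$ with $\one_{B_1}\le\chi\le\one_{B_2}$, and write $\chi_s=\chi(\cdot/s)$. For $\ell\le1/8$, let $W=N(P-\Id)\chi_\ell$. By Proposition \ref{cellprop},
\begin{equation}\label{W}
|W|\le CG\one_{\{|z|\le2\ell\}},\quad\|W\|_1\le C\ell,\quad|\nabla W|\le C\Gamma+C_*,\quad|D\Delta W+\chi_\ell QP|\le C_* .
\end{equation}
Matrices evaluated at $x-x'$ act on functions of $(y,y')$ through $(\xi,\xi')$. With $S=u\otimes u$, define
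\begin{gather*}
m(y)=\frac1N\int WS\,dy',\qquad J_1=m\otimes u+u\otimes m-\Big(\int m\Big)S,\qquad J=\frac1NWS-J_1,\\
F=S+J,\qquad w=J/S,\qquad f=1+w .
\end{gather*}
The function $w$ is symmetric. It is also \emph{centered}, by which we mean that $\int w(y,y')u(y')\,dy'=0$ for all $y$.

Derivatives of $m$ can be placed on $u$. Hence $NJ_1$, its time derivative and its first two space derivatives are bounded by $C\ell$. Also $F=(1-\chi_\ell)S+\chi_\ell PS-J_1$, where $P$ has bounded nonnegative entries and diagonal entries at least $c$. For large $N$ we obtain
\begin{equation}\label{w}
\begin{gathered}
c\le f\le C,\qquad N|w|\le CG\one_{\{|x-x'|\le2\ell\}}+C\ell,\\
N|\nabla_xw|\le C\Gamma+C_*,\qquad N|\Delta_xw|\le CK+C_* .
\end{gathered}
\end{equation}
Our reference law, which need not be normalized, is $\mu=u^{\otimes N}e^\Psi$ with $\Psi=\sum_{i<j}\log f_{ij}$. Set
\[
h=\rho/\mu,\qquad I=\E\sum_i|\nabla_{x_i}\log h|^2,\qquad\text{so that }\ \E\log h=H-\E\Psi .
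\]

The next lemma replaces the large deviation inequality of \cite{JW,LLN}. It is proved in Section \ref{ineq}.

\begin{lemma}\label{LD}
Let $v$ be centered, with $|v(y,y')|\le G(x-x')$. Suppose that $\int|v|\,dy\le b$ and $\int|v|\,dy'\le b$, where $0<b\le C$. For large $N$ and all $\lambda>0$,
\begin{align}
\E\frac1{N^2}\sum_{i\ne j}G_{ij}^2&\le\lambda^{-1}H+Ce^{C\lambda}\kappa,\label{LDa}\\
\E\sum_i\Big(\frac1N\sum_{j\ne i}v_{ij}\Big)^2&\le C(H+\kappa).\label{LDb}
\end{align}
If $v$ is also symmetric, then
\begin{equation}\label{LDc}
\Big|\E\frac1N\sum_{i<j}v_{ij}\Big|\le\lambda^{-1}H+C\lambda e^{C\lambda}(\kappa+bH)+\frac CN .
\end{equation}
\end{lemma}

We have $|\log f-w|\le CN^{-2}G^2$. Apply \eqref{LDa}, and apply \eqref{LDc} to $cNw$ with $b=C\ell$. Choosing $\lambda$ large, we find that for all sufficiently small $\ell$
\begin{equation}\label{equiv}
|\E\Psi|\le\tfrac12H+C\kappa .
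\end{equation}

\subsection{The entropy production}
For $\zeta\in\fs$, define
\[
Z_i^\zeta=\sum_{k\ne i}w((x_i,\zeta),y_k),\qquad\Theta_i^\zeta=\prod_{k\ne i}f((x_i,\zeta),y_k),\qquad Y_i=\sum_\zeta(Z_i^\zeta)^2+\frac1{N^2}\sum_{k\ne i}G_{ik}^2 .
\]
The subscript $\imj$ means that $k=j$ is omitted as well, so that the quantity does not depend on $y_j$. A missing superscript means $\zeta=\xi_i$. In particular, $\Theta_i=f_{ij}\Theta_\imj$. By \eqref{w} and Lemma \ref{LD},
\begin{equation}\label{Ysum}
c/N\le Y_\imj\le CY_i,\qquad\E\sum_iY_i\le C(H+\kappa).
\end{equation}
On $(M+1)$-dilute configurations, \eqref{pot1} gives $\sum_k|w((x_i,\zeta),y_k)|\le C$, and
\begin{equation}\label{Theta}
Y_\imj\le C,\qquad c\le\Theta_\imj^\zeta\le C,\qquad(\Theta_\imj^\zeta)^{\pm1}=1\pm Z_\imj^\zeta+O(Y_\imj).
\end{equation}
The same holds with the subscript $i$, and the constants are independent of $\ell$.

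Let $q=\cT/u$, write $q'=q(y')$, and let $\cA=a_\xi\Delta_x+a_{\xi'}\Delta_{x'}-\partial_t$. Since $\cA S=-(q+q')S$, the product rule gives
\begin{equation}\label{decomp}
\cE:=\frac{(\sum_ia_{\xi_i}\Delta_{x_i}+\cS^*-\partial_t)\mu}\mu=-\sum_iq(y_i)+\cE_1+\cE_2+\cE_3,
\end{equation}
where
\begin{align*}
\cE_1&=\sum_{i,j,k\text{ distinct}}a_{\xi_i}\nabla_{x_i}\log f_{ij}\cdot\nabla_{x_i}\log f_{ik},\\
\cE_2&=\frac1N\sum_{i<j}\sum_{\beta\in\fs^2}Q_{\alpha\beta}\frac{F_\beta}{F_\alpha}\bigg(\frac{\Theta_\imj^{\beta_1}\Theta_\jmi^{\beta_2}}{\Theta_\imj\Theta_\jmi}-1\bigg),\\
\cE_3&=\frac1N\sum_{i<j}\Big(\frac{N\cA J+QF+N(q+q')J}F\Big)_{ij}.
\end{align*}
In $\cE_2$ we have $\alpha=(\xi_i,\xi_j)$, and $Q$ and $F$ are evaluated at the positions $x_i,x_j$.

Let $\cS$ be the jump generator, whose adjoint is $\cS^*$. From \eqref{FP},
\[
\frac d{dt}\E\log h\le-a_-I+\E\frac{(\sum_ia_{\xi_i}\Delta_{x_i}-\partial_t)\mu}\mu+\E\,\cS\log h .
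\]
Jumps do not move particles, so the last term can be estimated at fixed positions. The inequality $\log s\le s-1$ gives $\sum\rho\,\cS\log h\le\sum\mu\,\cS h=\sum\rho\,\cS^*\mu/\mu$, where the sums are over all types. We use this on $\cD$.

On $\cD^c$ we write $\log h=\log\rho-\log\mu$ and use $\sum\rho\,\cS\log\rho\le\sum\rho\,\cS^*1$. Each of $\cS^*1$, $\cS\log\mu$ and $(\sum a_{\xi_i}\Delta_{x_i}-\partial_t)\mu/\mu$ is bounded by $C_*\sum K_{ij}$. (For $\cE_1$, use $\Gamma^2\le NK$.) Therefore
\begin{equation}\label{prod}
\frac d{dt}(H-\E\Psi)\le-a_-I+\E\one_\cD\cE+C_*\mathfrak n .
\end{equation}

\subsection{A replacement lemma}
Errors will be measured by
\[
\cY=\E\one_\cD\frac1N\sum_{i\ne j}K_{ij}Y_\imj .
\]
We write $A\approx B$ if, for every $\eta\in(0,1)$,
\[
|\E\one_\cD(A-B)|\le\eta I+C\eta^{-1}\cY+C_*\eta^{-1}(H+\kappa+\mathfrak n).
\]
It is important that the coefficient of $\cY$ does not depend on $\ell$. By \eqref{Ysum}, any quantity bounded on $\cD$ by $N^{-1}\sum(CK_{ij}+C_*)Y_\imj+C_*\sum Y_i+C_*$ is $\approx0$.

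Let $\cD_j\supset\cD$ be the event that the particles other than $j$ are $M$-dilute. It does not depend on $y_j$, and on it the whole configuration is $(M+1)$-dilute. Since $\mu/(u_j\Theta_j)$ does not depend on $x_j$ either, integration by parts gives, for vector fields $U_j$,
\begin{equation}\label{ibp}
\begin{split}
\Big|\sum_j\E\one_{\cD_j}\frac{\dv_{x_j}U_j}{u_j\Theta_j}\Big|&=\Big|\sum_j\E\one_{\cD_j}\frac{U_j\cdot\nabla_{x_j}\log h}{u_j\Theta_j}\Big|\\
&\le\eta I+\frac C\eta\sum_j\E\one_{\cD_j}|U_j|^2 .
\end{split}
\end{equation}
In each application, $|\dv_{x_j}U_j|+|U_j|^2\le C_*N\sum_iK_{ij}$ on $\cD_j$. We can thus replace $\cD_j$ by $\cD$ at both ends of \eqref{ibp}, at a cost $C_*\eta^{-1}\mathfrak n$. In particular,
\begin{equation}\label{rule}
|U_j|\le\frac1N\sum_{i\ne j}(C\Gamma_{ij}+C_*)\sqrt{Y_\imj+Y_\jmi}\ \text{ on }\cD_j\quad\Longrightarrow\quad\sum_j\frac{\dv_{x_j}U_j}{u_j\Theta_j}\approx0 .
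\end{equation}
Indeed, the Cauchy--Schwarz inequality and the second bound in \eqref{pot1} give $|U_j|^2\le N^{-1}\sum_i(CK_{ij}+C_*)(Y_\imj+Y_\jmi)$.

\begin{lemma}\label{replace}
Let $|V(y,y')|\le CK(x-x')+C_*$, and put $\bar V(y)=\int V(y,y')u(y')\,dy'$. For each $\zeta\in\fs$,
\begin{equation}\label{rep1}
\frac1N\sum_{i\ne j}\frac{V_{ij}}{f_{ij}}Z_\imj^\zeta\approx\sum_i\bar V(y_i)Z_i^\zeta .
\end{equation}
If $\bar V=0$, then also
\begin{equation}\label{rep2}
\frac1N\sum_{i\ne j}\frac{V_{ij}}{f_{ij}}\big(1-\Theta_\imj^{-1}\big)\approx0 .
\end{equation}
\end{lemma}

\begin{proof}
On $\cD$ we have $|f_{ij}^{-1}-\Theta_j^{-1}|\le CY_\jmi^{1/2}$. So we may replace $f_{ij}$ by $\Theta_j$ in \eqref{rep1}. Solving a Poisson equation in $x'$, write
\[
V(y,y')u(y')=\dv_{x'}U(y,y')+\hat V(y,\xi'),\qquad\hat V(y,\xi')=\int V(y,y')u(y')\,dx' .
\]
Here $|\hat V|\le C_*$, and $|U|\le C\Gamma+C_*$ by \eqref{conv}. Apply \eqref{rule} to $U_j=N^{-1}\sum_{i\ne j}U_{ij}Z_\imj^\zeta$. Since $Z_\imj^\zeta$ does not depend on $x_j$, the left side of \eqref{rep1} is
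\[
\approx\frac1N\sum_{i\ne j}\frac{\hat V(y_i,\xi_j)}{u_j\Theta_j}Z_\imj^\zeta\approx\sum_iZ_i^\zeta\,\frac1N\sum_{j\ne i}\frac{\hat V(y_i,\xi_j)}{u_j}.
\]
The second step uses $\sum_j|Z_i^\zeta-Z_\imj^\zeta|\le C$ and $|\Theta_j^{-1}-1|\le CY_j^{1/2}$. The kernel $\hat V(y,\xi')/u(y')-\bar V(y)$ is centered and bounded by $C_*$. Now \eqref{rep1} follows from the Cauchy--Schwarz inequality, \eqref{LDb} and \eqref{Ysum}.

For \eqref{rep2}, expand $\Theta_\imj^{-1}$ by \eqref{Theta}, and apply \eqref{rep1} to $V\one_{\{\xi=\zeta\}}$ for each $\zeta$.
\end{proof}

\subsection{Estimating $\cE_1$, $\cE_2$ and $\cE_3$}
We begin with $\cE_1$. Let $U_i=a_{\xi_i}u_i\sum_{j\ne i}(\Theta_\imj-1)\nabla_{x_i}w_{ij}$. Expanding the divergence gives
\[
\cE_1=\sum_i\frac{\dv_{x_i}U_i}{u_i\Theta_i}-\frac1N\sum_{i\ne j}\frac{V_{ij}}{f_{ij}}\big(1-\Theta_\imj^{-1}\big),\qquad V=\frac{Na_\xi\dv_x(u(y)\nabla_xw)}{u(y)} .
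\]
Since $w$ is centered, $\bar V=0$. By \eqref{w}, \eqref{rule} and \eqref{rep2},
\begin{equation}\label{E1}
\cE_1\approx0 .
\end{equation}

Next, \eqref{Theta} and the symmetry of $Q$ and $F$ give
\[
\cE_2\approx\sum_\zeta\frac1N\sum_{i\ne j}\frac{V_{ij}^\zeta}{f_{ij}}Z_\imj^\zeta,\qquad V^\zeta=\frac1{S_\alpha}\sum_\beta Q_{\alpha\beta}F_\beta\big(\one_{\{\beta_1=\zeta\}}-\one_{\{\alpha_1=\zeta\}}\big),
\]
where $\alpha=(\xi,\xi')$. Hence, by \eqref{rep1},
\begin{equation}\label{E2}
\cE_2\approx\frac1N\sum_{i\ne j}v^{(2)}_{ij},\qquad v^{(2)}(y,y')=N\sum_\zeta\bar V^\zeta(y)\,w((x,\zeta),y').
\end{equation}
The kernel $v^{(2)}$ is centered and bounded by $CG$. Put $\cT_F(y)=\int QF\,dy'$. The columns of $Q$ sum to zero, so $\int\cT_F=0$ and $\sum_\xi\bar V^\zeta(x,\xi)u(x,\xi)=-\cT_F(x,\zeta)$. Consequently,
\begin{equation}\label{mean2}
\int v^{(2)}(y',y)u(y')\,dy'=-N\int w(y,y')\cT_F(y')\,dy' .
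\end{equation}
Moreover, $QF-QPS=-(1-\chi_\ell)Q(P-\Id)S-QJ_1$, and so
\begin{equation}\label{TF}
|\cT_F-\cT|\le\mathfrak e+C_*/N .
\end{equation}

We turn to $\cE_3$, where the cell problem is used. We have
\[
\Delta_x(WS)=(\Delta W)S+2\dv_x(W\nabla_xS)-W\Delta_xS,
\]
and likewise in $x'$. By the last bound in \eqref{W},
\[
\big|(D\Delta W)S+QF+QJ_1\big|\le|(1-\chi_\ell)QS|+C_*\le C_*,
\]
since $(1-\chi_\ell)Q$ vanishes unless $r\ge\ell$. Let $U^0=2a_\xi W\nabla_xS$ and
\[
U(y,y')=U^0(y,y')-u(y')\int U^0(y,y'')\,dy'' .
\]
The subtracted term and its divergence in $x$ are bounded. Thus $|U|\le CG$, $|\dv_xU|\le CK+C_*$ and $\int U\,dy'=0$. Altogether,
\begin{equation}\label{resid}
N\cA J+QF=\dv_xU(y,y')+\dv_{x'}U(y',y)+R-QJ_1,
\end{equation}
where $R$ is symmetric and $|R|\le C_*G$. Integrate in $y'$ and use $\int J\,dy'=0$. This gives
\begin{equation}\label{mean3}
\int R(y,y')\,dy'=\cT_F(y)+O(1/N).
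\end{equation}

The two divergences in \eqref{resid} contribute to $\cE_3$ the quantity
\[
\frac1N\sum_{i\ne j}\frac{\dv_{x_i}U_{ij}}{F_{ij}}=\sum_i\frac{\dv_{x_i}U_i}{u_i\Theta_i}+\frac1N\sum_{i\ne j}\frac{\dv_{x_i}U_{ij}}{S_{ij}f_{ij}}\big(1-\Theta_\imj^{-1}\big),
\]
where now $U_i=N^{-1}\sum_{j\ne i}U_{ij}/u_j$. The first sum on the right is $\approx0$ by \eqref{ibp} and \eqref{LDb}. The second is $\approx0$ by \eqref{rep2}. The contribution of $QJ_1$ is $\approx0$, because $|QJ_1|\le CK/N$ and $Y_\imj\ge c/N$. In the remaining terms we may replace $1/F$ by $1/S$, with error at most $C_*N^{-2}\sum G_{ij}^2$. Hence
\begin{equation}\label{E3}
\cE_3\approx\frac1N\sum_{i<j}\Big(\frac RS+N(q+q')w\Big)_{ij}.
\end{equation}

\subsection{Conclusion}
By \eqref{decomp}, \eqref{E1}, \eqref{E2} and \eqref{E3}, we have $\cE\approx N^{-1}\sum_{i<j}v_{ij}$, where
\[
v(y,y')=\frac RS+(Nw-1)(q+q')+v^{(2)}(y,y')+v^{(2)}(y',y)
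\]
is symmetric and bounded by $C_*G$. From \eqref{mean2}, \eqref{mean3} and $\int\cT=0$,
\[
\bar v(y):=\int v(y,y')u(y')\,dy'=\frac{\cT_F-\cT}u(y)+N\int w(y,y')(\cT-\cT_F)(y')\,dy'+O(1/N).
\]
By \eqref{TF}, $|\bar v|\le C\mathfrak e+C_*/N$. Also $\int\bar vu=O(1/N)$. The entropy inequality and Hoeffding's lemma give
\[
\Big|\E\sum_i\Big(\bar v(y_i)-\int\bar vu\Big)\Big|\le H+CN\|\bar v\|_\infty^2 .
\]
The kernel $v(y,y')-\bar v(y)-\bar v(y')+\int\bar vu$ is symmetric and centered, so \eqref{LDc} applies to it after division by $C_*$. Taking $\eta=\min(a_-,1)/2$ in the definition of $\approx$, we deduce from \eqref{prod} that
\begin{equation}\label{diffineq}
\frac d{dt}(H-\E\Psi)\le-\frac{a_-}2I+C_1\cY+C_*(H+\kappa+N\mathfrak e^2+\mathfrak n),
\end{equation}
with $C_1$ independent of $\ell$. The last ingredient, proved in the next section, absorbs $\cY$.

\begin{lemma}\label{absorb}
Let $\eta>0$. For all sufficiently small $\ell$ there is $C_*=C_*(\eta,\ell)$ such that, for large $N$ and $t\le T$,
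\[
\int_0^t\cY\le\eta\int_0^tI+C_*\Big(\kappa+\int_0^tH\Big).
\]
\end{lemma}

Take $\eta=a_-/(2C_1)$, and fix $\ell$ so small that this lemma and \eqref{equiv} hold. Integrating \eqref{diffineq} and using \eqref{negl}, we obtain
\[
H(t)\le3H(0)+C_*(\kappa+N\mathfrak e^2)+C_*\int_0^tH .
\]
Gr\"onwall's lemma proves Proposition \ref{stab}, and with it Theorem \ref{main}. \qed

\section{The Two Inequalities (Proof of Lemmas \ref{LD} and \ref{absorb})}\label{ineq}

\subsection{The large deviation inequality}
As in \cite{LLN}, we reveal the particles one at a time. Here it is diluteness, rather than boundedness of the kernel, that controls the increments.

\begin{proof}[Proof of Lemma \ref{LD}]
Let $A_j=A_j(y_1,\dots,y_j)$ satisfy $|A_j|\le CN^2$ everywhere, and $|A_j|\le B$ whenever $x_1,\dots,x_{j-1}$ are $M$-dilute. Let $A_j'$ be $A_j$ times the indicator of this event. The function
\[
\prod_j\frac{u_je^{\lambda A_j'}}{\int u_je^{\lambda A_j'}dy_j}
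\]
is a probability density, so the entropy of $\rho$ relative to it is nonnegative. This means that
\[
\lambda\,\E\sum_jA_j'\le H+\E\sum_j\log\int u_je^{\lambda A_j'}dy_j .
\]
By Lemma \ref{dilute}, $\E\sum_j|A_j-A_j'|\le C/N$. Expanding the exponential, we obtain
\begin{align}
\E\sum_jA_j&\le\frac H\lambda+e^{\lambda B}\,\E\sum_j\int A_ju_j\,dy_j+\frac CN&&\text{if }A_j\ge0,\label{pos}\\
\Big|\E\sum_jA_j\Big|&\le\frac H\lambda+\lambda e^{\lambda B}\,\E\sum_j\int A_j^2u_j\,dy_j+\frac CN&&\text{if }\int A_ju_j\,dy_j=0 .\label{cent}
\end{align}
For \eqref{LDa}, take $A_j=2N^{-2}\sum_{k<j}G_{jk}^2$ in \eqref{pos}. Here $B\le C$ by \eqref{kernels} and \eqref{pot1}.

Now let
\[
\mathsf z_m(y)=\frac1N\sum_{k\le m}v(y,y_k),\qquad\Sigma=\max_{m\le N}N\,\E\|\mathsf z_m\|^2,
\]
with norm and inner product taken in $L^2(u\,dy)$. Expanding the square gives
\[
N\|\mathsf z_m\|^2\le C\kappa+\sum_{j\le m}A_j,\qquad A_j=2\langle\mathsf z_{j-1},v(\cdot,y_j)\rangle .
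\]
These $A_j$ satisfy the condition in \eqref{cent}, with $B\le Cb$. By Schur's test, $\int A_j^2u_j\,dy_j\le Cb^2\|\mathsf z_{j-1}\|^2$. Taking $\lambda=c/b$ with $c$ small, we get $\Sigma\le C\kappa+CbH+\Sigma/2$. Hence
\[
\Sigma\le C(\kappa+bH).
\]
If $v$ is symmetric, \eqref{cent} with $A_j=\mathsf z_{j-1}(y_j)$ now gives \eqref{LDc}. For any centered $v$, \eqref{pos} with $\lambda=1$ gives $\E\sum_j\mathsf z_{j-1}(y_j)^2\le C(H+\kappa)$. The same holds when the order of the particles is reversed, and the two bounds together give \eqref{LDb}.
\end{proof}

\subsection{Absorbing the three-body error}
We first prove a form bound of Kato type.

\begin{lemma}\label{kato}
Let $K'$ and $\tau$ be as in \eqref{pot2}. Suppose that $b_\imj$ does not depend on $x_j$, that $0\le b_\imj\le C_*Y_\imj$, and that $b_\imj\le\bar b$ on $\cD_j$. Then
\[
\E\one_\cD\frac1N\sum_{i\ne j}K'_{ij}b_\imj\le C\bar b\big([K']+\tau^{\delta/2}\big)I+C_*(H+\kappa).
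\]
\end{lemma}

\begin{proof}
Fix $j$ and all variables except $x_j$, in such a way that $\cD_j$ holds. Put
\[
V(x)=\frac1N\sum_{i\ne j}K'(x-x_i)b_\imj,\qquad\phi=\int_0^\tau p_t*V\,dt .
\]
Then $-\Delta\phi=V-p_\tau*V$, and by \eqref{pot2}, $0\le\phi\le A:=C\bar b([K']+\tau^{\delta/2})$. Integration by parts and Young's inequality give
\[
\int\frac{-\Delta\phi}{A+\phi}\,h\,dx_j\le\int|\nabla_{x_j}\sqrt h|^2dx_j .
\]
Therefore
\[
\int Vh\,dx_j\le2A\int|\nabla_{x_j}\sqrt h|^2dx_j+2\|p_\tau\|_\infty\|V\|_1\int h\,dx_j .
\]
As a function of $x_j$, $\rho$ is a constant multiple of $hu_j\Theta_j$, and $c\le u_j\Theta_j\le C$. Integrate over the other variables, sum over $j$, and use \eqref{Ysum}.
\end{proof}

At the critical scale $[K]$ is not small, so this lemma alone does not control close encounters of three particles. For those we use a Lyapunov function of the positions.

\begin{proof}[Proof of Lemma \ref{absorb}]
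We show that, for $L\ge1$ and $\tau\le1$, the lemma holds with $\eta$ replaced by $C(L^{-1}+\ell^{\delta/2}+\tau^{\delta/2})$. By \eqref{conv}, $[K]\le C\gamma$. If $\gamma\le1/L$, it suffices to apply Lemma \ref{kato} with $K'=K$ and $b_\imj=Y_\imj$. For large $N$ this covers $d=1$.

Assume then that $d\ge2$ and $\gamma>1/L$. Define $\ep>r$ by $g(\ep)=N/L$, and put $s=L\ep$. For large $N$,
\begin{equation}\label{scale}
s\le1/8,\qquad N(2s)^{d_*}\le1,\qquad G\ge N/C_*\ \text{ on }B_{2s}.
\end{equation}
Let $n_\imj(\ep)$ be the number of $k\ne i,j$ with $|x_k-x_i|\le\ep$. Set $K^{\rm near}=K\one_{\{|z|\le\ep\}}$, and let $K^{\rm far}$ be the minimum of $K$ and its value at $|z|=\ep$. On $\cD$,
\begin{equation}\label{split}
K_{ij}Y_\imj\le K^{\rm far}_{ij}Y_\imj+K_{ij}Y_\imj\one_{\{n_\imj(\ep)=0\}}+CK^{\rm near}_{ij}n_\imj(\ep).
\end{equation}
Lemma \ref{kato} handles the first term, since $[K^{\rm far}]\le Cg(\ep)/N=C/L$ by \eqref{conv}. It also handles the second. Indeed, if $n_\imj(\ep)=0$, then $G_{ik}\le N/L$ for all $k\ne i,j$. By \eqref{w}, \eqref{pot1} and \eqref{pot3}, we then have $Y_\imj\le C(L^{-1}+\ell^{\delta/2})$ on $\cD_j$.

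For the third term, let $\psi\ge0$ be the radial solution of $-\Delta\psi=K^{\rm near}$ in $B_{2s}$ with zero boundary values. Gauss's theorem and \eqref{kernels} give $|\nabla\psi|\le C\Gamma$, and hence $\psi\le Cs\Gamma$. Define
\[
\Lambda=\frac1N\sum_{i,j,k\text{ distinct}}(\psi\chi_s)(x_i-x_j)\,\chi_s(x_i-x_k)\ge0,\qquad K''=s^{-1}\Gamma\one_{\{|z|\le2s\}} .
\]
Reactions do not change $\Lambda$. Whatever the types are,
\begin{equation}\label{lyap}
\sum_ia_{\xi_i}\Delta_{x_i}\Lambda\le\frac1N\sum_{i\ne j}\Big(-2a_-K^{\rm near}_{ij}n_\imj(\ep)+CK''_{ij}n_\imj(2s)\Big).
\end{equation}
By \eqref{init} and \eqref{scale}, the initial mean of $\Lambda$ is at most $CN^2s^d\le C_*\|G\|_2^2\le C_*\kappa$. Since $d\ge2$ and $r<s$, we have $K''\le C\Gamma^2\le CNK$. So $\cD^c$ contributes at most $C\mathfrak n$ to the mean of the last term in \eqref{lyap}. Integrating \eqref{lyap} against $\rho$ and in time, we get
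\[
\int_0^t\E\frac1N\sum_{i\ne j}K^{\rm near}_{ij}n_\imj(\ep)\le C_*\kappa+C\int_0^t\E\one_\cD\frac1N\sum_{i\ne j}K''_{ij}n_\imj(2s).
\]
The new kernel satisfies $\|K''\|_1\le C$ and
\[
[K'']\le\frac C{Ns}\int_0^{2s}g(r+s')\,ds'\le\frac C{Ns}\big(\ep g(r)+2sg(\ep)\big)\le\frac CL .
\]
By \eqref{scale}, $n_\imj(2s)\le C_*Y_\imj$ everywhere, and $n_\imj(2s)\le2M$ on $\cD_j$. A last application of Lemma \ref{kato} completes the proof.
\end{proof}

\section{Optimality (Proof of Theorem \ref{sharp})}\label{lower}

We may assume $T\le1$. Only the column $(1,1)$ of $Q$ is nonzero, and no reaction produces the pair $(1,1)$. Hence $QP=\mathsf pQ$, where $\mathsf p=P_{(1,1),(1,1)}\ge c$. Since $\mathsf G\ge cg(r)$ on $B_r\times B_r$, equation \eqref{cell} gives
\begin{equation}\label{deplete}
1-\mathsf p\ge c\gamma\quad\text{on }B_r .
\end{equation}
Let $\tilde u$ solve \eqref{PDE} with $\mathsf A=\mathsf pQ\,dz$ and initial value $\bar\rho_0$. For this function $\mathfrak e=0$, so Proposition \ref{stab} and \eqref{pinsker} give
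\begin{equation}\label{tilde}
\sup_{t\le T}\|\rho_{1,N}-\tilde u\|_{L^1}^2\le C\kappa/N .
\end{equation}
Let $u=\bar\rho$ be the solution in case (i) or (ii), and let $\bar H=\sup_{t\le T}H(t)$. In this section, $u_\xi$ denotes the component $u(\cdot,\xi)$. By symmetry, $u_2=u_3$.

\subsection{The term $\kappa/N$}
Let $\phi(\xi)=\one_{\{\xi=2\}}-\one_{\{\xi=3\}}$. For an even function $\psi$, put
\[
O_\psi=\sum_{i<j}\phi(\xi_i)\phi(\xi_j)\psi(x_i-x_j).
\]
The diffusion acts on $O_\psi$ by replacing $\psi$ with $2a_2\Delta\psi$. A reaction between $i$ and $j$ has the outcomes $(2,3)$ and $(3,2)$ with equal probability. Terms involving a third particle therefore cancel on average, and the mean jump of $O_\psi$ is $-\psi(x_i-x_j)$. Also $\E O_\psi=0$ at time zero. It follows that
\[
-\E O_G(t)=\E\sum\big(p_{2a_2(t-t')}*G\big)(X^i_{t'}-X^j_{t'}),
\]
where the sum runs over the reactions $(t',\{i,j\})$ with $t'\le t$.

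Each summand is at least $cg(r+\sqrt{t-t'})$, and $\int_0^{T/2}g(r+\sqrt s)\,ds\ge c\kappa$. The mass of $\tilde u_1$ decreases by at least $c$ during $[0,T/2]$. So by \eqref{tilde}, the expected number of reactions in this interval is at least $cN$ for large $N$. Hence
\[
-\int_0^T\frac1N\E O_G(t)\,dt\ge c\kappa .
\]
The kernel $\phi(\xi)\phi(\xi')G(x-x')$ is symmetric, and it is centered because $u_2=u_3$. By \eqref{LDc}, for $\lambda\le1$,
\[
c\kappa\le\lambda^{-1}\bar H+C\lambda(\kappa+\bar H)+C/N .
\]
A small fixed $\lambda$ gives $\bar H\ge c\kappa$ for large $N$.

\subsection{The terms $\gamma^2$ and $r^4$}
Let $\mathfrak d=\sup_{t\le T}\|u-\tilde u\|_{L^1}$. By \eqref{pinsker}, \eqref{tilde} and the bound just proved, $\mathfrak d^2\le C\bar H/N$. Subtracting the equations for $\tilde u$ and $u$, we find
\[
\frac d{dt}\int(\tilde u_1-u_1)=O(\mathfrak d)+\int\big(\cT_{\mathsf pQ}(u)-\cT_{\mathsf A}(u)\big)(x,1)\,dx,
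\]
where $\mathsf A$ is the measure defining $u$. In case (i), the last integral equals
\[
2\iint(\Phi^r(1-\mathsf p))(z)\,u_1(x)u_1(x-z)\,dx\,dz,
\]
which is at least $c\gamma$ by \eqref{deplete}. In case (ii), it equals
\[
\iint(\Phi^r\mathsf p)(z)\big(u_1(x)-u_1(x-z)\big)^2dx\,dz\ge c|\hat u_1(k)|^2\int\Phi(z)\sin^2(\pi rk\cdot z)\,dz
\]
for any Fourier mode $k$. Choose $k\ne0$ with $\hat u_1(k)\ne0$ at time zero. The right side is then at least $cr^2$ on a fixed initial time interval. Integration in time gives $\mathfrak d\ge c\gamma$ in case (i), and $\mathfrak d\ge cr^2$ in case (ii). This proves Theorem \ref{sharp}. \qed

\section{Appendix: The Cell Problem and the Limit Equations}\label{appen}

\begin{proposition}\label{cellprop}
Equation \eqref{cell} has a unique bounded solution $P$. It is even and commutes with the swap. Its entries lie in $[0,C]$, its diagonal entries are at least $c$, and
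\[
N|P-\Id|\le CG,\qquad N|\nabla P|\le C\Gamma\qquad\text{for }|z|\le1/2 .
\]
Moreover, $\Qe$ is a rate matrix and $|\Qe-\bar Q|\le C\gamma$. If $d\ge3$, then $\Qe$ is a Lipschitz function of $\gamma$ alone. If $d=2$, then
\[
\Qe=\Big(\Id-\frac\gamma{2\pi}\bar QD^{-1}\Big)^{-1}\bar Q+O(1/N).
\]
\end{proposition}

\begin{proof}
Let $B_t$ be a Brownian motion with generator $\Delta$ started at $z$, and let $\theta\le\infty$ be its exit time from $\Omega$. Solve
\[
\dot{\mathsf M}_t=N^{-1}\mathsf M_tQ(B_t)D^{-1},\qquad\mathsf M_0=\Id .
\]
The matrix $QD^{-1}$ has nonnegative off-diagonal entries and zero column sums. So $\mathsf M_t$ has nonnegative entries and unit column sums. The variable $A=N^{-1}\int_0^\theta|Q(B_t)|\,dt$ has mean at most $C\gamma$. Hence $\mathsf M_\theta$ is well defined, and its diagonal entries are at least $e^{-CA}$.

By the Markov property, $P(z)=D^{-1}\E_z[\mathsf M_\theta]D$ solves \eqref{cell}. Conversely, for any bounded solution $P$, the process $\mathsf M_tDP(B_t)$, stopped at $\theta$, is a bounded martingale with limit $\mathsf M_\theta D$. This proves uniqueness, and hence the symmetries. The bounds on the entries follow from the formula for $P$ and Jensen's inequality. The bounds on $P-\Id$, $\nabla P$ and $\Qe-\bar Q$ follow from \eqref{cell}, since $\mathsf G\le Cg(|z-z'|)$ and $|\nabla_z\mathsf G|\le C|z-z'|^{1-d}$.

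The average of $\mathsf G(z,z')$ over $|z|=1/2$ is a positive constant, independent of $z'\in B_r$. So the average of $P-\Id$ over this sphere is a positive multiple of $D^{-1}\Qe$. Thus $\Qe$ has nonnegative off-diagonal entries. Its column sums vanish because those of $Q$ do.

For $d\ge3$, rescaling space by $r$ turns the equation for $\mathsf M$ into the one with $r=1$ and with $\gamma$ in place of $N^{-1}$. Duhamel's formula then gives Lipschitz dependence on $\gamma$.

For $d=2$ and $z,z'\in B_r$, we have $\mathsf G(z,z')=g(r)/(2\pi)+O(1+|\log(|z-z'|/r)|)$. Hence $P=\Id+\frac\gamma{2\pi}D^{-1}\Qe+O(1/N)$ on $B_r$. Multiply by $Q$, integrate, and solve for $\Qe$. The inverse in the resulting formula is the resolvent of a Markov generator, so it is bounded.
\end{proof}

For the local equation, global existence of classical solutions is known \cite{CGV,FMT}. Lemma \ref{barrier} gives a short proof with the uniformity in $\mathsf A$ that we need.

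\begin{proposition}\label{wellposed}
Let $\mathsf A$ be a finite measure with values in rate matrices, and let $\bar\rho_0$ be a strictly positive $C^2$ probability density. Then \eqref{PDE} has a unique global classical solution with initial value $\bar\rho_0$, and it is a probability density at all times. On $[0,T]$, the functions $u$, $1/u$, $\partial_tu$, $\nabla u$ and $\nabla^2u$ have bounds which depend on $\mathsf A$ only through an upper bound for its total variation.
\end{proposition}

\begin{proof}
The contraction principle gives a unique local solution with values in $C^2$. Let $U=\sum_\xi u(\cdot,\xi)$. For $u\ge0$,
\[
\cT_{\mathsf A}(u)\ge-C\|u\|_\infty u,\qquad|\cT_{\mathsf A}(u)|\le C\|u\|_\infty U,\qquad\sum_\xi\cT_{\mathsf A}(u)(x,\xi)=0 .
\]
The first property preserves positivity. The third gives $\partial_tU=\sum_\xi a_\xi\Delta u(\cdot,\xi)$, so mass is conserved.

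With $\varphi$ from Lemma \ref{barrier}, the integral $\int\varphi(t_1-t,x'-x)U(t,x')\,dx'$ is therefore nonincreasing in $t\le t_1$. Hence $\int_{B(x,s)}U(t_1)\le Cs^{d-2+2\delta}$. Covering the torus by balls of radius $\sqrt t$, we get $\|p_t*U(t_1)\|_\infty\le Ct^{\delta-1}$ for bounded $t$. Duhamel's formula now yields the linear inequality
\[
\|u(t)\|_\infty\le\|\bar\rho_0\|_\infty+C\int_0^t(t-t')^{\delta-1}\|u(t')\|_\infty\,dt' .
\]
Thus $u\le C$, and then $u\ge e^{-Ct}\min\bar\rho_0$.

Since $\cT_{\mathsf A}$ is quadratic and commutes with translations, $\nabla u$ and then $\nabla^2u$ solve linear equations whose zeroth order operators and sources are bounded in $L^\infty$. Gr\"onwall's lemma bounds them, so the solution is global. The equation itself then bounds $\partial_tu$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BJW} D. Bresch, P.-E. Jabin and Z. Wang, Mean field limit and quantitative estimates with singular attractive kernels, \emph{Duke Math. J.} 172 (2023).
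\bibitem{CGV} M. C. Caputo, T. Goudon and A. Vasseur, Solutions of the 4-species quadratic reaction-diffusion system are bounded and $C^\infty$-smooth, in any space dimension, \emph{Anal. PDE} 12 (2019).
\bibitem{ESY} L. Erd\H{o}s, B. Schlein and H.-T. Yau, Derivation of the Gross--Pitaevskii equation for the dynamics of Bose--Einstein condensate, \emph{Ann. of Math.} 172 (2010).
\bibitem{FMT} K. Fellner, J. Morgan and B. Q. Tang, Global classical solutions to quadratic systems with mass control in arbitrary dimensions, arXiv:1808.01315.
\bibitem{HR1} A. Hammond and F. Rezakhanlou, The kinetic limit of a system of coagulating Brownian particles, arXiv:math/0408395.
\bibitem{HR2} A. Hammond and F. Rezakhanlou, The kinetic limit of a system of coagulating planar Brownian particles, arXiv:math/0507522.
\bibitem{IMS1} S. A. Isaacson, J. Ma and K. Spiliopoulos, Mean field limits of particle-based stochastic reaction-diffusion models, arXiv:2003.11868.
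\bibitem{IMS2} S. A. Isaacson, J. Ma and K. Spiliopoulos, How reaction-diffusion PDEs approximate the large-population limit of stochastic particle models, arXiv:2009.01392.
\bibitem{JW} P.-E. Jabin and Z. Wang, Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels, \emph{Invent. Math.} 214 (2018).
\bibitem{JM} M. Jara and O. Menezes, Non-equilibrium fluctuations for a reaction-diffusion model via relative entropy, arXiv:1810.03418.
\bibitem{Jas} R. Jastrow, Many-body problem with strong forces, \emph{Phys. Rev.} 98 (1955).
\bibitem{KPV} S. Kamin, L. A. Peletier and J. L. V\'azquez, On the Barenblatt equation of elasto-plastic filtration, \emph{Indiana Univ. Math. J.} 40 (1991).
\bibitem{Lac} D. Lacker, Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions, \emph{Probab. Math. Phys.} 4 (2023).
\bibitem{LN} R. Lang and X. X. Nguyen, Smoluchowski's theory of coagulation in colloids holds rigorously in the Boltzmann--Grad limit, \emph{Z. Wahrsch. Verw. Gebiete} 54 (1980).
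\bibitem{LLN} T. S. Lim, Y. Lu and J. Nolen, Quantitative propagation of chaos in a bimolecular chemical reaction-diffusion model, \emph{SIAM J. Math. Anal.} 52 (2020), 2098--2133; arXiv:1906.01051.
\bibitem{LZ} T. S. Lim and S. Zhang, Entropic chaos of mixed mean-field jump processes, arXiv:2511.22926.
\bibitem{NOR} G. Nappo, E. Orlandi and H. Rost, A reaction-diffusion model for moderately interacting particles, \emph{J. Stat. Phys.} 55 (1989).
\bibitem{Oel} K. Oelschl\"ager, On the derivation of reaction-diffusion equations as limit dynamics of systems of moderately interacting stochastic processes, \emph{Probab. Theory Related Fields} 82 (1989).
\bibitem{Szn} A.-S. Sznitman, Propagation of chaos for a system of annihilating Brownian spheres, \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem{Yau} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, \emph{Lett. Math. Phys.} 22 (1991).
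\end{thebibliography}
\end{document}
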